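\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{construction}[theorem]{Construction}
\numberwithin{equation}{section}

\def\ZZ{\mathbb Z}\def\RR{\mathbb R}\def\CC{\mathbb C}\def\PP{\mathbb P}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cC{\mathcal C}\def\cE{\mathcal E}
\def\D{\mathcal D}\def\cH{\mathcal H}\def\cO{\mathcal O}\def\cP{\mathcal P}
\def\cU{\mathcal U}\def\FF{\mathbf F}\def\pt{\mathrm{pt}}\def\eps{\varepsilon}
\DeclareMathOperator{\Stab}{Stab}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}\DeclareMathOperator{\Ext}{Ext}
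\DeclareMathOperator{\ext}{ext}\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\gldim}{gldim}\DeclareMathOperator{\coh}{Coh}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}
\def\Geo{\Stab^{\mathrm{Geo}}}\def\Gen{\Stab^{\mathrm{gen}}}

\title[Stability conditions on anticanonical rational surfaces]
{Contractibility of spaces of stability conditions on rational surfaces via an anticanonical curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S$ be a complex rational surface with a smooth anticanonical curve $C$. We assume nothing about the Picard rank of $S$ or the positivity of $C$. We prove that the whole space $\Stab(S)$ of Bridgeland stability conditions is homotopy equivalent to the open subset on which a general point of $C$ is stable. If $S$ has no $(-2)$-curves, we deduce that $\Stab(S)$ is connected and contractible. This applies to the blow-up of $\PP^2$ at any number of very general points of a smooth cubic.

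\vskip .3cm
{\parindent=0pt \it Key words.}
Bridgeland stability conditions, Rational surfaces, Contractibility, Semiorthogonal decompositions.

\vskip .3cm
{\parindent=0pt \it 2020 Mathematics Subject Classification.}
14F08 (14J26, 18G80).
\end{abstract}
\maketitle

%=========================================================
\section{Introduction}
%=========================================================
\subsection{The contractibility problem}
Bridgeland \cite{Bri07} associated to a smooth projective variety $X$ a complex manifold $\Stab(X)$ of stability conditions. We always require the support property with respect to the numerical Grothendieck group. It was long expected that $\Stab(X)$ is contractible, but in dimension three it can have infinitely many components \cite{Nor26,OY26}. For curves and surfaces the known results include the following.
\begin{itemize}
\item $\Stab(X)$ is contractible for curves \cite{Bri07,Oka06,Mac07}.
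\item It is contractible for surfaces with finite Albanese map \cite{FLZ22,Rek23}, and for several classes of surfaces fibred over a curve of positive genus \cite{DV26}.
\item The principal component $\Stab^\dag(X)$ is contractible for K3 surfaces of Picard rank one \cite{BB17}. The case of higher rank is announced in \cite{FLL26}, and the other components are studied in \cite{Ouc26}.
\item $\Stab^\dag(\PP^2)$ is contractible \cite{Li17}.
\item On every surface, the locus $\Geo(X)$ where all skyscraper sheaves are stable of one phase is contractible \cite{Rek23}.
\end{itemize}

\subsection{Global dimension and width}
Fan, Li, Liu and Qiu \cite{FLLQ} looked for the mechanism behind contractibility. They showed that $\Stab^\dag(\PP^2)$ contracts along the global dimension function $\gldim$ into the closure of $\Geo(\PP^2)$, and left the equality $\Stab(\PP^2)=\Stab^\dag(\PP^2)$ as a conjecture. Their calculation rests on the classification of exceptional triples on $\PP^2$ and on the Le Potier curve. No such description is available for a rational surface of large Picard rank.

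In this paper we replace $\gldim$ by the \emph{width} $\phi^+(\cO_y)-\phi^-(\cO_y)$ of a skyscraper sheaf, which Bayer and Bridgeland \cite{BB17} used on K3 surfaces. For $y$ on an anticanonical curve the width can be decreased at an arbitrary stability condition. This needs no classification of stable objects, and no knowledge of the component in which one starts.

\subsection{The anticanonical case}
Let $S$ be a smooth complex projective rational surface, and let $C\in|-K_S|$ be a smooth connected curve. Write $\Gen(S)$ for the open set of stability conditions for which $\cO_y$ is stable for a general $y\in C$.

\begin{theorem}[Theorems~\ref{thm:gen} and~\ref{thm:contr}]\label{thm:1}
Let $(S,C)$ be as above.
\begin{itemize}
\item The inclusion $\Gen(S)\hookrightarrow\Stab(S)$ is a homotopy equivalence.
\item If $S$ contains no smooth rational curve of self-intersection $-2$, then $\Stab(S)$ is contractible. In particular $\Stab(S)=\Stab^\dag(S)$.
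\end{itemize}
\end{theorem}

The first statement allows any value of $K_S^2$ and any configuration of $(-2)$-curves. It covers all weak del Pezzo surfaces and all rational elliptic surfaces with a section. The second covers the blow-up of $\PP^2$ at $n$ very general points of a smooth cubic, for every $n$. For $n\geq9$ these surfaces have infinitely many $(-1)$-curves. For $n\geq10$ the class $-K_S$ is not nef, and for $n=10$ they are specializations of Krah's surfaces with a phantom \cite{Kra24}. The case $n=0$ shows that the results of \cite{FLLQ} hold on all of $\Stab(\PP^2)$.

The main tool is Proposition~\ref{prop:trace}. Take a triangle $A\to\cO_y\to B$ with $y\in C$ general and $\Hom^{\leq0}(A,B)=0$. Then $\Hom^i(A,B)=0$ for \emph{all} $i$. We promote this to semiorthogonal decompositions along which the stability condition is glued, and then move their components against each other.

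Restriction to an anticanonical curve was used to study semiorthogonal decompositions by Pirozhkov \cite{Pir23}, following Addington \cite{Add16}, and then by Borisov and Kemboi \cite{BK24}. In their work semiorthogonality is the hypothesis, while here it is the conclusion. The comparison of exceptional objects by their anticanonical slopes goes back to \cite{KO95}, and gluing to \cite{CP10}. Our homotopies use Li's convexity theorem \cite{Li25}.

\subsection{Remaining cases}
When $S$ has $(-2)$-curves, we do not prove that $\Gen(S)$ is contractible. We also make no claim about the sublevel sets of $\gldim$ for $S\neq\PP^2$.

%=========================================================
\section{Preliminaries}
%=========================================================
\subsection{The category}
Put $\D=\D^b(\coh S)$ and let $j\colon C\to S$ be the inclusion. All functors are derived. The group $K_0(S)$ is a lattice, equal to its numerical quotient. We fix a norm $\|\cdot\|$ on it and write $\pt=[\cO_x]$. Since $\omega_S=\cO(-C)$, Serre duality gives a triangle
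\begin{equation}\label{eq:res}
\RHom(X,Y)^*[-2]\to\RHom(Y,X)\to\RHom_C(j^*Y,j^*X).
\end{equation}
An object $X$ is \emph{rigid} if $\Ext^1(X,X)=0$. There are only countably many rigid objects up to isomorphism.

A semiorthogonal decomposition $\langle\cB,\cA\rangle$ has $\RHom(\cA,\cB)=0$. We write $aW\to W\to bW$ for the triangle with $aW\in\cA$ and $bW\in\cB$. A statement holds for \emph{general} $y\in C$ if it holds outside a countable set.

\subsection{The elliptic curve}
We use Atiyah's classification \cite{Ati57} in the following form. Let $\nu$ be the phase for slope stability on $C$, normalized so that points have phase $0$ and vector bundles have phases in $(-1,0)$. We call $\nu$ the \emph{slope}, and keep the word phase for $S$.

Every object of $\D^b(C)$ is a direct sum of semistable objects. We write $\nu^\pm$ for their extreme slopes. An object with one-dimensional endomorphism space is stable. The stable objects of a given slope have the same primitive class, and the determinant identifies them with a component of $\Pic(C)$. Let $F,G$ be stable. If $\nu(G)-\nu(F)\notin\ZZ$, then $\Hom^p(F,G)\neq0$ exactly when $0<\nu(G)+p-\nu(F)<1$. If $\nu(F)=\nu(G)$, then $\RHom(F,G)$ is $\CC\oplus\CC[-1]$ for $F\cong G$ and zero otherwise.

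\subsection{Stability conditions}
For $\sigma=(Z,\cP)$ we write $\phi^\pm(E)$ for the extreme phases of the Harder--Narasimhan (HN) factors of $E$, and $m(E)$ for its mass. The support property says that $\|E\|\leq\kappa|Z(E)|$ for all semistable $E$ and some constant $\kappa$. The functor $\mathcal{RH}om(-,\cO_S)[2]$ fixes every $\cO_x$ and acts on $\Stab(S)$, reversing phases. The word ``dually'' refers to this action.

\begin{lemma}\label{lem:fam}
Let $(N_y)$ be the fibres of a perfect complex on $V\times S$, where $V$ is a smooth connected curve. Their stable factors have only finitely many classes and phases. For all but finitely many $y$, the number $\phi^+(N_y)$ takes its least value and $\phi^-(N_y)$ its greatest value.
\end{lemma}
\begin{proof}
The $N_y$ are built from a fixed generator of $\D$ with boundedly many cones and shifts. So their masses and phases are bounded, and the support property gives the first claim. For the second, approximate $\sigma$ and its rotations by stability conditions with rational central charge. Their hearts are noetherian, so they induce hearts on $V\times S$ \cite{AP06}. Each cohomology object of the family then has a maximal torsion subobject, and the quotient is flat over $V$. Hence the set of degrees in which $N_y$ has cohomology is smallest for almost all $y$.
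\end{proof}

The \emph{width} $w(\sigma)$ is the value of $\phi^+(\cO_y)-\phi^-(\cO_y)$ at a general $y\in C$. It is continuous in $\sigma$. If one $\cO_y$ is stable, then the general one is semistable on a neighbourhood of $\sigma$, and so it is stable because $\pt$ is primitive. Thus $\Gen(S)$ is open.

The next lemma is the deformation theory of a morphism with a fixed lift of its target \cite[Appendix]{BOR20}, combined with Artin approximation.

\begin{lemma}\label{lem:def}
In the situation of Lemma~\ref{lem:fam}, a triangle $A\to N_y\to B$ with $\RHom(A,B)=0$ extends to a family of such triangles over an \'etale neighbourhood of $y$.
\end{lemma}

We need the following facts on geometric stability conditions, normalized so that $Z(\pt)=-1$ and points have phase $1$; see \cite{AB13} and \cite[Section~5]{Del25}.
\begin{itemize}
\item[(G1)] Such a stability condition is determined by $Z$. One has $\im Z=H\cdot c_1-\beta\rk$ with $H$ ample, and $\cP(0,1]$ is the tilt of $\coh S$ at $H$-slope $\beta$. The ray $Z+\alpha\rk$, $\alpha\geq0$, lifts to $\Geo(S)$.
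\item[(G2)] A charge of this form occurs if $\re Z>0$ on all real classes of positive rank in $\ker\im Z$ which satisfy the Bogomolov inequality.
\end{itemize}

\subsection{Convex fibres}
Put $\theta=\im Z$, and let $\FF(\sigma)$ be the path component of $\sigma$ in the fibre of $\im Z$. By \cite[Proposition~2.16]{Li25}, all members of $\FF(\sigma)$ have the same heart $\cP(0,1]$, their slicings are at distance less than $1$, and $\re Z$ identifies $\FF(\sigma)$ with an open convex set. Replacing $Z$ by $e^{-i\pi c}Z$ defines $\FF_c(\sigma)$, on which $\cP(c,c+1]$ is constant. A condition $\phi^+(E)<u$ or $\phi^-(E)>u$ cuts out a convex subset of a fibre, since it amounts to linear inequalities on the subobjects or quotients of a cohomology object of $E$.

\begin{lemma}\label{lem:valid}
Let $W$ and $\lambda$ be real linear forms on $K_0(S)$.
\begin{enumerate}
\item If $W(E)\geq\eps\|E\|$ for some $\eps>0$ and all stable $E$ with $|\phi(E)|<\eps$, then $W+i\theta$ is the charge of a point of $\FF(\sigma)$.
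\item The ray $Z+s\lambda$, $s\geq0$, lies in $\FF(\sigma)$ if and only if $\liminf\lambda(E_n)/\|E_n\|\geq0$ for all sequences of stable objects with $\phi(E_n)\to0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The forms $W_s$ on the segment from $\re Z$ to $W$ satisfy the hypothesis with a common $\eps<\frac12$. Suppose the segment lifts up to $s$, and let $E\in\cP(0,1]$ be $\sigma_s$-semistable. If $E$ had a subobject in $\cP(1-\eps,1]$ and a quotient in $\cP(0,\eps)$, then $W_s$ would be negative on the first and positive on the second, which is impossible. So one of the forms $\pm W_s+\kappa\theta$ is at least $\eps\|\cdot\|$ on all $\sigma$-stable factors of $E$, with $\kappa$ independent of $s$ and $E$. The support property is therefore uniform in $s$, and Bridgeland's deformation theorem lifts the whole segment.

(2) One direction follows from (1). Conversely, suppose $Z+s\lambda$ lies in $\FF(\sigma)$. The distance bound gives $(\re Z+s\lambda)(E_n)\geq-\kappa_s|\theta(E_n)|$ for $n\gg0$. Divide by $s\|E_n\|$, and let first $n$ and then $s$ tend to infinity.
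\end{proof}

\begin{lemma}\label{lem:retract}
Fix $c$. Let $V\subset U$ be open subsets of $\Stab(S)$, or of a slice on which $Z(\pt)$ or $\re Z(\pt)$ is prescribed. Suppose that for all $\sigma\in U$ the sets $U\cap\FF_c(\sigma)$ and $V\cap\FF_c(\sigma)$ are convex and non-empty. Then $V\hookrightarrow U$ is a homotopy equivalence.
\end{lemma}
\begin{proof}
For $\sigma\in U$ choose a change of the central charge which moves $\sigma$ into $V$ along a segment of its fibre. The same change works near $\sigma$. Glue these choices with a partition of unity. By convexity the resulting straight-line homotopy ends in $V$, and it preserves both $U$ and $V$.
\end{proof}

%=========================================================
\section{Truncations of skyscraper sheaves}
%=========================================================
\subsection{The trace of a truncation}
\begin{definition}
A \emph{truncation} at $y\in C$ is a triangle $A\to\cO_y\to B$ in $\D$ with $\Hom^{\leq0}(A,B)=0$. Its \emph{trace} is $T=\Cone(j^*A\to\cO_y)\in\D^b(C)$.
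\end{definition}

The trace fits into triangles on $C$
\begin{equation}\label{eq:alphabeta}
j^*A\to\cO_y\xrightarrow{\alpha}T,\qquad j^*B\to T\xrightarrow{\beta}\cO_y[2].
\end{equation}

\begin{lemma}\label{lem:filtration}
For $X\in\D$ there is a triangle
\begin{equation}\label{eq:XT}
\RHom(X,B)\to\RHom_C(j^*X,T)\to\RHom(A,X)^*.
\end{equation}
If $A'\to\cO_{y'}\to B'$ is a second truncation, with trace $T'$, there are triangles
\begin{equation}\label{eq:TT}
\begin{gathered}
N\to\RHom_C(T',T)\to\RHom(A,B')^*,\\
\RHom(A',B)[-1]\to N\to\RHom_C(\cO_{y'},\cO_y).
\end{gathered}
\end{equation}
\end{lemma}
\begin{proof}
The octahedral axiom for $A\to j_*j^*A\to\cO_y$ gives a triangle $B\to j_*T\to A\otimes\omega_S[2]$, and hence \eqref{eq:XT}. Under Grothendieck duality its second arrow corresponds to $T\to j^*A[1]=j^!(A\otimes\omega_S[2])$. We obtain a commutative square
\[
\begin{array}{ccc}
\RHom_C(\cO_{y'},T)&\longrightarrow&\RHom(\cO_{y'},A\otimes\omega_S[2])\\
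\downarrow&&\downarrow\\
\RHom_C(j^*A',T)&\longrightarrow&\RHom(A',A\otimes\omega_S[2]).
\end{array}
\]
The fibres of its rows are $\RHom_C(\cO_{y'},\cO_y)$ and $\RHom(A',B)$. The fibres of its columns are $\RHom_C(T',T)$ and $\RHom(A,B')^*$. Take for $N$ the total fibre.
\end{proof}

\begin{proposition}\label{prop:trace}
For any truncation, either $T$ is stable and $\RHom(A,B)=0$, or $T=0$ and $\RHom(A,B)=\CC[-1]$.
\end{proposition}
\begin{proof}
Put $V^p=\Hom^p(A,B)$, which vanishes for $p\leq0$. Apply \eqref{eq:TT} with both truncations equal. Then $H^{<0}(N)=0$ and $H^0(N)=\CC$. Hence $\Hom^{-p}(T,T)=(V^p)^*$ for $p\geq2$, and there is an exact sequence
\[
0\to\Hom^{-1}(T,T)\to(V^1)^*\to\CC\to\Hom(T,T)\to0.
\]
This settles the case $T=0$. Otherwise $\Hom(T,T)=\CC$, so $T$ is stable. It then has no negative self-extensions, and all $V^p$ vanish.
\end{proof}

\begin{lemma}\label{lem:general}
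Let $y\in C$ be general, and consider a truncation at $y$ with $A,B\neq0$. Then $T\neq0$ and $0<\nu(T)<2$. If $\nu(T)>1$, then $B$ is rigid.
\end{lemma}
\begin{proof}
As $\Pic(S)$ is countable, we may assume that no $\cO_C(my)$ with $m\geq1$ extends to $S$. Comparing determinants gives $T\neq0$. So $\RHom(A,B)=0$, and
\[
\RHom(A,A)=\RHom_C(j^*A,\cO_y),\qquad\RHom(B,B)=\RHom_C(\cO_y,j^*B)[-1].
\]
In particular neither $\alpha$ nor $\beta$ in \eqref{eq:alphabeta} is an isomorphism. If $\alpha\neq0$, then $0<\nu(T)\leq1$. If $\beta\neq0$, then $1\leq\nu(T)<2$. If moreover $\nu(T)>1$, then $j^*B[-2]$ is a vector bundle, so $B$ is rigid. It remains to show that $\alpha=\beta=0$ forces $\nu(T)=1$.

In this case $j^*A=\cO_y\oplus T[-1]$ and $j^*B=T\oplus\cO_y[1]$. By \eqref{eq:res} we get $\ext^{i+1}(B,A)=\ext^i(A,A)+\ext^i(B,B)$ for all $i$. Consider the triangle
\[
\RHom(B,A)\to\RHom_S(\cO_y,\cO_y)\to\RHom(A,A)\oplus\RHom(B,B).
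\]
The second arrow is non-zero on the identity. Counting dimensions, the first arrow is non-zero in degree $1$. So by varying the connecting map $B\to A[1]$ we deform $\cO_y$ non-trivially, and obtain triangles $A\to\cO_x\to B$ for $x$ in a dense subset of a curve $\Gamma\ni y$. For these $x$ we have $\RHom(A,\cO_x)=\RHom(A,A)$. By semicontinuity, $\ext^i(A,\cO_x)\geq\ext^i(A,A)$ for all $x\in\Gamma$ and all $i$. If $\nu(T)\neq1$, the formula for $j^*A$ shows that this fails at every point of $C\setminus\{y\}$. Then $\cO_S(\Gamma)|_C=\cO_C(my)$, a contradiction.
\end{proof}

\subsection{Gluing}
Let $\D=\langle\cB,\cA\rangle$, and put $A_y=a\cO_y$ and $B_y=b\cO_y$. By Proposition~\ref{prop:trace} the traces $T_y$ are stable. They form a family over $C$, so they have a common slope, which we call the \emph{slope of the decomposition}. The line bundle $\det T_y\otimes\cO_C(-y)$ does not depend on $y$. Hence each stable object of this slope is $T_y$ for exactly one $y$. By \eqref{eq:XT} and \eqref{eq:res}, for $X\in\cA$ and $Y\in\cB$ we have
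\begin{equation}\label{eq:frame}
\begin{gathered}
\RHom_C(T_y,j^*X)=\RHom(A_y,X)[-1],\qquad\RHom_C(j^*Y,T_y)=\RHom(Y,B_y),\\
\RHom(Y,X)=\RHom_C(j^*Y,j^*X).
\end{gathered}
\end{equation}

We write a t-structure as $(\cU,\cU^\perp)$, with $\cU[1]\subset\cU$.

\begin{lemma}\label{lem:glue}
Let $\D=\langle\cB,\cA,\cA_0\rangle$, where $\cA_0$ may be zero. Let $t$ be the slope of the decomposition with left part $\cB$, and let $N_y\in\cA$ and $B_y\in\cB$ be the components of $\cO_y$. Let $(\cU,\cU^\perp)$ be a bounded t-structure on $\langle\cB,\cA\rangle$. Assume that $B_y\in\cU^\perp$ and $N_y\in\cU[-1]$ for all $y\in C$, and that $N_y\in\cU$ for some $y$. Then
\begin{equation}\label{eq:bounds}
\nu^+(j^*aX)\leq t-1\quad\text{for }X\in\cU^\perp,\qquad
\nu^-(j^*bY)>t\quad\text{for }Y\in\cU,
\end{equation}
and the functors $a$ and $b$ on $\langle\cB,\cA\rangle$ are t-exact.
\end{lemma}
\begin{proof}
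By \eqref{eq:frame}, $\RHom_C(T_y,j^*aX)=\RHom(N_y,X)[-1]$. This lies in degrees $\geq1$ for all $y$, and in degrees $\geq2$ for some $y$. Likewise $\RHom_C(j^*bY,T_y)=\RHom(Y,B_y)$ lies in degrees $\geq1$ for all $y$. This proves \eqref{eq:bounds}. By \eqref{eq:frame} again,
\[
\Hom(bY[-1],aX)=0\quad\text{for }Y\in\cU,\ X\in\cU^\perp.
\]
Let $Y\in\cU$, and let $aY\to X$ be the truncation to $\cU^\perp$. It factors through $aX$. By the vanishing just proved it extends to a morphism $Y\to X$, which must be zero. So $X=0$, and $aY,bY\in\cU$. Now let $X\in\cU^\perp$, and let $Y\to bX$ be the truncation to $\cU$. It factors through $bY$, so it lifts to $X$ and is zero. Thus $bX,aX\in\cU^\perp$.
\end{proof}

\begin{remark}\label{rem:shear}
Suppose $\cP(>c)\subset\cU\subset\cP(\geq c)$ for a stability condition on $\langle\cB,\cA\rangle$. As $a$ and $b$ are exact, $\cA$ and $\cB$ meet the heart in Serre subcategories. So both are closed under taking HN factors, and the stability condition restricts to them.

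Now let $\cA_0=0$ and $\cU=\cP(>0)$. On the heart we have $0\leq\theta\circ a\leq\theta$. By Lemma~\ref{lem:valid}, the charge $Z+s\,\theta\circ a+s'\,\theta\circ b$ lies in $\FF(\sigma)$ for all real $s,s'$. It has the same stable objects in $\cA$ and in $\cB$ as $\sigma$. We call this \emph{shearing} the two components. For $s\gg0$, a given object of $\cA\cap\cP(0,1)$ acquires phases close to $0$. For $s'\ll0$, a given object of $\cB\cap\cP(0,1]$ acquires phases close to $1$. The same applies to $\cP(>c)$ and $\FF_c(\sigma)$.
\end{remark}

\begin{definition}
A decomposition $\D=\langle\cB,\cA\rangle$ has the \emph{gap} $(\psi,\phi)$, where $\psi<\phi$, if $B_y\in\cP(\leq\psi)$ and $A_y\in\cP(\geq\phi-1)$ for all $y\in C$, and $A_y\in\cP(\geq\phi)$ for general $y$.
\end{definition}

In this case Lemma~\ref{lem:glue} applies to $\cU=\cP(>c)$ for all $c\in[\psi,\phi)$. Having a gap is an open condition on $\sigma$.

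%=========================================================
\section{Decomposition of a stability condition}
%=========================================================
Call $\sigma$ \emph{generic} if $Z(u)$ and $Z(v)$ are linearly independent over $\RR$ whenever $u,v\in K_0(S)$ are not proportional and $(\theta(u),\theta(v))\neq(0,0)$. The generic points are dense in every fibre $\FF(\sigma)$. The main result of this section splits off one component at a time.

\begin{proposition}\label{prop:peel}
Let $\D=\langle\cB,\cA\rangle$ have slope $t\geq0$, and let $\cB\neq0$ be closed under taking HN factors. Put $\phi=\max_{y\in C}\phi^+(B_y)$. If $\phi^+(B_y)=\phi$ for general $y$, assume that $\sigma$ is generic and $\phi\notin\ZZ$. Then one of the following holds, where stability is taken in $\cB$.
\begin{itemize}
\item[(e)] There is a stable exceptional $E$ of phase $\phi$ with $\RHom(E,B_y)=\CC^n$, $n>0$, for all $y$.
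\item[(t)] There is a stable exceptional $E$ of phase $\phi$ with $j^*E\cong T_y$ for one $y$. Then $\RHom(E,B_z)$ is $\CC\oplus\CC[-1]$ for $z=y$ and zero otherwise.
\item[(c)] For every $y$ the first HN factor $M_y$ of $B_y$ is stable of phase $\phi$. The $M_y$ are the skyscraper sheaves of an admissible subcategory $\D^b(\PP^1)\subset\cB$, and $j^*M_y$ is semistable of slope $t$.
\item[(s)] For every $y$ the first HN factor $M_y$ of $B_y$ is stable of phase $\phi$. We have $t<1$, and $\Cone(M_y\to B_y)$ is rigid for general $y$.
\end{itemize}
In cases \textup{(c)} and \textup{(s)}, $T_y$ is a stable factor of $j^*M_y$. In the first three cases, let $\cC$ be $\langle E\rangle$ or $\D^b(\PP^1)$, and write $\cB=\langle\cB',\cC\rangle$. Then $\cB'$ is closed under taking HN factors, and $B'_y\in\cP(\leq\phi)$ for all $y$. The new slope $t'$ satisfies
\[
\textup{(e)}\ \ t-1<t'-1<\nu(j^*E)<t,\qquad\textup{(t)}\ \ t'=t,\qquad\textup{(c)}\ \ t'=t+1.
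\]
\end{proposition}

\begin{proof}
Some $B_y$ is non-zero. Otherwise \eqref{eq:frame} would give $j^*\cB=0$ and $\RHom(\cB,\cA)=0$, while $\D$ is indecomposable.

\textbf{Step 1:} Suppose some $B_y$ receives a non-zero map from a stable exceptional object $E\in\cB$ of phase $\phi$. We show that (e) or (t) holds.

By \eqref{eq:res}, $j^*E$ is stable. By \eqref{eq:frame}, $\Hom(j^*E,T_y)\neq0$, and $\Hom^{<0}(j^*E,T_z)=0$ for all $z$. So either $t-1<\nu(j^*E)<t$ or $j^*E\cong T_y$. These are cases (e) and (t). The new trace is the cone of $j^*E\otimes\RHom(E,B_z)\to T_z$, which gives the claims on $t'$.

Since $E$ is simple, $E\otimes\Hom(E,B_z)$ injects into the HN factor of $B_z$ of phase $\phi$. It follows that $B'_z\in\cP(\leq\phi)$. Let $\cU\subset\cB$ be generated under extensions by $E$ and $\cP(>\phi)$. As $\Hom(E,B_z')=0$, we have $B_z'\in\cU^\perp$. Lemma~\ref{lem:glue} and Remark~\ref{rem:shear} now apply.

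\textbf{Step 2:} Assume from now on that there is no such exceptional object. Let $E\in\cB$ be stable of phase $\phi$ with $\Hom(E,B_y)\neq0$. Let $A$ be the largest subobject of the first HN factor of $B_y$ which is an iterated extension of $E$, and put $B=\Cone(A\to B_y)$. The map $\cO_y\to B$ defines a truncation. Its trace $T$ sits in a triangle $j^*A\to T_y\to T$. We show that $T\neq0$ and $\nu(T)\geq t+1$.

The highest non-zero $\Ext$ functor on the extension closure of $E$ is right exact in both variables. So $\RHom(A,A)$ and $\RHom(E,E)$ end in the same degree. Also $\Hom(A,A)=\CC$ only if $A=E$.

Suppose $T=0$. Then $\RHom(A,B_y)=\CC\oplus\CC[-1]$ and $\RHom(A,B)=\CC[-1]$. Hence $\Hom(A,A)=\CC$, $\ext^1(A,A)=\ext^2(A,A)$, and the higher groups vanish. As $j^*A=T_y$, the triangle \eqref{eq:res} gives $\Ext^2(A,A)=0$. So $A=E$ is exceptional, which we excluded.

Thus $\RHom(A,B)=0$ and
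\begin{equation}\label{eq:AA}
\RHom(A,A)=\RHom_C(j^*A,T_y),\qquad\chi(A,A)=\chi(T_y,T).
\end{equation}
If $\nu(T)\leq t$, then $T[-1]$ is a summand of $j^*A$. This gives $\Hom^{<0}(A,B_z)\neq0$ for some $z$, against the choice of $\phi$. If $t<\nu(T)<t+1$, then $\RHom(A,A)$ lies in degrees $\leq1$ and $\chi(A,A)>0$. The same then holds for $E$, so $E$ is exceptional. This proves the claim. It also shows that $T_y$ is a stable factor of $j^*A$.

\textbf{Step 3:} We show that every $B_y$ has a stable first HN factor $M_y$ of phase $\phi$.

First, $A=E$. Otherwise $\dim\Hom(A,A)\geq2$, and \eqref{eq:AA} forces $T\cong T_y[1]$. Then $[j^*A]=2[T_y]$, so $[j^*E]=[T_y]$ is primitive, while $\chi(E,E)=0$. But Riemann--Roch gives $\chi(E,E)\equiv r^2+(r-1)d\pmod2$, where $r$ and $d$ are the rank and degree of $j^*E$. This is odd when $(r,d)$ is primitive.

By Lemmas~\ref{lem:def} and~\ref{lem:fam}, the triangle $A\to B_y\to B$ deforms to a general point $z$, with first term in $\cP(\phi)$ and last term in $\cP(\leq\phi)$. So $\phi^+(B_z)=\phi$ for general $z$, and hence for all $z$. By assumption $\sigma$ is generic and $\phi\notin\ZZ$. Therefore $[A]=q[M_y]$ for some $0<q\leq1$.

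Let $y$ be general. By Lemma~\ref{lem:general}, $\nu(T)\leq2$, with equality only if $B=0$. By the same lemma, \eqref{eq:AA} also holds for $M_y$ and its trace. From $\chi(A,B_y)=\chi(A,A)$ and $\chi(M_y,B_y)=\chi(M_y,M_y)$ we get $q=1$ or $\chi(A,A)=0$. In the second case either $B=0$ and $q=1$, or $\nu(T)=t+1$. If $\nu(T)=t+1$, then $[j^*A]=2[T_y]$ and $[j^*M_y]\in\{0,2[T_y]\}$, so again $q=1$. Thus $M_y$ is stable, and $\chi(M_y,M_y)\leq0$.

For arbitrary $y$ we still have $\chi(M_y,M_y)\leq0$, by proportionality. So the trace attached to $M_y$ is non-zero. Both $A$ and $M_y$ therefore deform to non-zero subobjects of a general $M_z$, that is, to $M_z$ itself. Hence $q=1$, and $\nu(T)$ is independent of $y$.

\textbf{Step 4:} If $\nu(T)>t+1$, then Lemma~\ref{lem:general} gives (s). We show that $\nu(T)=t+1$ gives (c).

Put $B'_z=\Cone(M_z\to B_z)$. In \eqref{eq:TT} for $y\neq z$, the outer terms lie in degrees $\geq2$ and $\leq-1$, while the two traces have the same slope. So $\RHom(M_y,B'_z)=0$ for all $y,z$. Then $\RHom(M_y,M_z)=\RHom_C(j^*M_y,T_z)$ lies in degrees $0$ and $1$ and has Euler characteristic zero. By stability it is $\CC\oplus\CC[-1]$ if $M_y\cong M_z$, and zero otherwise.

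By Lemma~\ref{lem:def}, $y\mapsto M_y$ is a morphism from $C$ to the algebraic space of simple complexes \cite{Lie06}. That space is smooth of dimension one along the image $M$. The morphism has finite fibres, so $M$ is open. It is separated, because the $M_y$ are stable of one phase. So $M$ is a smooth projective curve, and it carries a universal object by Tsen's theorem. By the criterion of \cite{BO95}, this object embeds $\D^b(M)$ as an admissible subcategory of $\cB$, left orthogonal to all $B_z'$. As $K_0(S)$ is finitely generated, $M\cong\PP^1$. Finally apply Lemma~\ref{lem:glue} with $\cU=\cP(\geq\phi)$.
\end{proof}

We call the factors $M_y$ of cases (c) and (s) \emph{mobile}. A mobile factor determines $y$ up to finitely many choices. So for general $y$ it is not an HN factor, or a stable factor, of a rigid object.

\begin{construction}\label{con:chain}
Start from $\cA_0=0$ and $\cB_0=\D$, and apply Proposition~\ref{prop:peel} repeatedly. We obtain \emph{blocks} $\cC_1,\cC_2,\dots$ with phases $\phi_1\geq\phi_2\geq\cdots$, and decompositions $\D=\langle\cB_i,\cA_i\rangle$ with $\cA_i=\langle\cC_i,\dots,\cC_1\rangle$. Their slopes satisfy $0=t_0\leq t_1\leq\cdots\leq2$. If case (s) occurs, we take all of the remaining category as a last block, of type (s). The rank of $K_0(\cB_i)$ drops at each step, so the process is finite.

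For $\cC_i=\langle E_i\rangle$ put $s_i=\nu(j^*E_i)$. If $\phi_i>\phi_{i+1}$, then $\langle\cB_i,\cA_i\rangle$ has the gap $(\phi_{i+1},\phi_i)$. A general $\cO_y$ has no component in the blocks of type (t).
\end{construction}

%=========================================================
\section{Contraction via the width}
%=========================================================
\begin{theorem}\label{thm:gen}
The inclusion $\Gen(S)\hookrightarrow\Stab(S)$ is a homotopy equivalence.
\end{theorem}

The proof occupies this section. Shearing brings the width below $1$. To make the general point stable, we then have to close gaps and cross walls.

\subsection{Large width}
\begin{proposition}\label{prop:large}
Let $k\geq1$ be an integer, and suppose that $\cO_y\in\cP(0,k+1)$ for general $y$. Then $\FF(\sigma)$ contains a point at which $\cO_y\in\cP(\frac12,k+\frac12)$ for general $y$.
\end{proposition}
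\begin{proof}
The hypothesis holds on all of $\FF(\sigma)$, so we may assume that $\sigma$ is generic. Run Construction~\ref{con:chain} as long as the phases exceed $k$. Suppose case (s) does not occur. We get a decomposition to which Lemma~\ref{lem:glue} applies with $\cU=\cP(>k)$. The part of a general $\cO_y$ in $\cP(k,k+1)$ lies in $\cA$, and its part in $\cP(0,1]$ lies in $\cB$. Shear $\cA$ down and $\cB$ up.

If case (s) occurs, then no HN factor of a general $\cO_y$ of phase below $1$ is mobile. The dual argument applies.
\end{proof}

\subsection{Closing a gap}
\begin{lemma}\label{lem:close}
Let $\D=\langle\cB,\cA\rangle$ have the gap $(\psi,\phi)$, with $0<\psi<\phi<1$. Assume that for some $\eps>0$
\begin{equation}\label{eq:margin}
\Hom\bigl(\cB\cap\cP(\psi-\eps,\psi],\ \cA\cap\cP[\phi,\phi+\eps)\bigr)=0.
\end{equation}
Put $s_*=\cot\pi\psi-\cot\pi\phi$. Then the charges $Z+s\,\theta\circ a$, for $0\leq s\leq s_*$, define a path $\sigma_s$ in $\FF(\sigma)$. The $\sigma$-stable objects of $\cA$ and of $\cB$ are $\sigma_{s_*}$-stable. At $\sigma_{s_*}$, those in $\cA\cap\cP(\phi)$ have phase $\psi$.
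\end{lemma}
\begin{proof}
We may take $\eps$ small.

\textbf{Step 1:} We show that the path exists.

Let $E$ be stable with phase close to $0$, and put $X=aE$ and $Y=bE$. For each $c\in(\psi,\phi)$, the sequence $X\to E\to Y$ is short exact in $\cP(c-1,c]$. So $X\in\cP[\phi-1,\phi(E)]$ and $Y\in\cP[\phi(E),\psi]$. Let $X^-$ be the HN quotient of $X$ with phases below $\phi-1+\eps$, and $X'$ the kernel. Let $Y^+$ be the HN subobject of $Y$ with phases above $\psi-\eps$, and $Y'$ the quotient.

Consider $\ell=\re Z+s_*\,\theta\circ a-\cot(\pi\psi)\theta$. On a semistable object of phase $u$, it equals $|Z|\sin\pi(\phi-u)/\sin\pi\phi$ in $\cA$, and $|Z|\sin\pi(\psi-u)/\sin\pi\psi$ in $\cB$. So $m(X')+m(Y')\leq\kappa\,\ell(E)$, where $\kappa$ denotes a constant independent of $E$.

By \eqref{eq:margin}, $\Ext^1(Y^+,X^-)=0$. Hence $E$ has a subobject of class $[X']+[Y^+]$, with quotient of class $[X^-]+[Y']$. Stability of $E$ gives $m(Y^+)\leq\kappa\,m(X')$ and $m(X^-)\leq\kappa\,m(Y')$. Altogether $\|E\|\leq\kappa\,\ell(E)$. Since $\theta(E)/\|E\|$ is small, Lemma~\ref{lem:valid}(1) applies.

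\textbf{Step 2:} We show that, for $s\leq s_*$, the $\sigma$-semistable objects of $\cA$ and $\cB$ are $\sigma_s$-semistable.

This is a closed condition on $s$. If it holds at some $s<s_*$, the decomposition has a gap at $\sigma_s$, and so also nearby. The nearby stability conditions then restrict to $\cA$ and $\cB$. On each of these the charge varies by an element of $\mathrm{GL}_2^+(\RR)$, so the semistable objects do not change.

\textbf{Step 3:} Let $E$ be a $\sigma$-stable object of $\cA$ or $\cB$, and let $W\subset E$ be a $\sigma_{s_*}$-stable subobject of the same phase $u$. We show that $W$ lies in the same component as $E$. By Step 2 this implies $W=E$.

Take $s$ slightly below $s_*$, and $c$ in the gap of $\sigma_s$. If $u\notin\psi+\ZZ$, then $W\to E\to E/W$ is short exact in a shift of $\cP_s(c-1,c]$, and we use Remark~\ref{rem:shear}. Let $u\in\psi+\ZZ$. After a shift, $W$, $aW$ and $bW$ lie in $\cP_s(c-1,c]$ for a sequence $s\to s_*$. Then $\ell\geq0$ on all HN factors of $aW$ and $bW$, while $\ell(W)=0$. This forces $aW\in\cP(\phi-1)$ and $bW\in\cP(\psi)$. By \eqref{eq:margin} the triangle $aW\to W\to bW$ splits, so $W$ lies in $\cA$ or in $\cB$. Semiorthogonality and \eqref{eq:margin} show that this is the component of $E$.
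\end{proof}

Assume now that $\sigma$ is generic and that $\cO_y\in\cP(0,1)$ for general $y$. Then Construction~\ref{con:chain} can be run to its end. Different blocks have independent classes, so a phase in $(0,1)$ belongs to at most one block.

\begin{lemma}\label{lem:margin}
Let $0<\phi_{i+1}<\phi_i<1$. The decomposition $\langle\cB_i,\cA_i\rangle$ satisfies \eqref{eq:margin} in each of the following cases:
\begin{enumerate}
\item $\cC_i$ has type \textup{(e)}, and $\cC_{i+1}$ has type \textup{(t)}, or type \textup{(e)} with $s_i<s_{i+1}$;
\item $\cC_i$ has type \textup{(e)}, and $\cC_{i+1}$ has type \textup{(c)} or \textup{(s)};
\item $\cC_i$ has type \textup{(c)}, and $\cC_{i+1}$ has type \textup{(t)} or \textup{(c)}.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $X\in\cA_i\cap\cP[\phi_i,\phi_i+\eps)$ and $Y\in\cB_i\cap\cP(\phi_{i+1}-\eps,\phi_{i+1}]$, with $\eps$ small. By \eqref{eq:frame} we can compute $\Hom(Y,X)$ on $C$. By \eqref{eq:bounds},
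\begin{equation}\label{eq:rough}
\nu^+(j^*X)\leq t_i,\qquad\nu^-(j^*Y)>t_i-1.
\end{equation}
Apply Lemma~\ref{lem:glue} in the gap above $\cC_i$. It shows that $X$ is an extension of an object $X''\in\cC_i\cap\cP[\phi_i,\phi_i+\eps]$ by an object $X'$ with $\nu^+(j^*X')\leq t_{i-1}-1$. If $\cC_{i+1}$ is not of type (s), we use the gap below it in the same way. Then $Y$ is an extension of an object $Y'$ with $\nu^-(j^*Y')>t_{i+1}$ by an object $Y''\in\cC_{i+1}\cap\cP(\phi_{i+1}-\eps,\phi_{i+1}]$.

\textbf{Case 1.} Here $X''$ and $Y''$ are multiples of $E_i$ and $E_{i+1}$. So $\nu^+(j^*X)\leq s_i<s_{i+1}\leq\nu^-(j^*Y)$. For type (t), note that $s_{i+1}=t_i$.

\textbf{Case 2.} By \eqref{eq:rough}, $\Hom(Y,X')=0$. The functor $\Hom(-,E_i)$ on $\cB_i$ is represented by an object $R$, and it suffices to show that $\phi^+(R)<\phi_{i+1}$. Let $W\in\cB_i$ be stable of phase at least $\phi_{i+1}$. Then $\Hom^{<0}(W,B_{i,y})=0$ for all $y$. Also $\Hom(W,B_{i,y})=0$ unless $W\cong M_y$, which happens for only finitely many $y$. By \eqref{eq:frame}, $\nu^-(j^*W)\geq t_i>s_i$. Hence $\Hom(W,R)=0$.

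\textbf{Case 3.} On a block $\D^b(\PP^1)$ the points are stable. So the stable factors of $X''$ are points and objects $\cO(n)[1]$ with $n\ll0$. The restriction of a point to $C$ has slope $t_i-1$. The restriction of $\cO(n)[1]$ is stable, and its slope tends to $t_i-1$ modulo $2$. With \eqref{eq:rough} this gives $\nu^+(j^*X)<t_i-\frac12$. In the same way $\nu^-(j^*Y)>t_i-\frac12$ if $\cC_{i+1}$ has type (c). For type (t) this bound is clear.
\end{proof}

\subsection{Small width}
\begin{proposition}\label{prop:small}
If $\cO_y\in\cP(0,1)$ for general $y$, then $\FF(\sigma)$ meets $\Gen(S)$.
\end{proposition}
\begin{proof}
Take $\sigma$ generic, and let $G_1,\dots,G_p$ be the HN factors of a general $\cO_y$. Each is either a multiple of a stable exceptional object or mobile. For the factors below one of type (s), this follows from the dual construction, and none of them is mobile. If $p=1$ we are done, since $\pt$ is primitive. Let $p\geq2$.

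To \emph{cross} a gap $(\phi_{i+1},\phi_i)$ satisfying \eqref{eq:margin} means to move to $\sigma_{s_*}$, and then to a nearby generic point of $\FF(\sigma)$ at which the two phases are exchanged. By Lemma~\ref{lem:close}, the $G_l$ of other phases remain HN factors.

\textbf{Step 1:} Let $G_l$ lie in a block $\cC_i$ of type (e) or (c). We show that, without changing $G_1,\dots,G_p$, we can arrange that $G_{l+1}$ lies in the next block.

Otherwise $\cC_{i+1}$ has type (t), and we cross the gap between $\cC_i$ and $\cC_{i+1}$. The gaps above and below $\cE=\langle\cC_{i+1},\cC_i\rangle$ persist, and so do the later blocks. Let $z\in C$ be the point attached to $E_{i+1}$. At $\sigma_{s_*}$, the first HN factor of the component of $\cO_z$ in $\cE$ has class $[G_l]+[E_{i+1}]$. After crossing, this class has larger phase than $G_l$.

Restart the construction at $\cB_{i-1}$. The first new block lies in $\cE$ and has type (t). What is left of $\cE$ contains $G_l$, and its $K_0$ has the same rank as that of $\cC_i$. So the second new block is that of $G_l$. Nothing of $\cE$ then remains, since a category with a stability condition and $K_0=0$ is zero. The number of blocks between $G_l$ and $G_{l+1}$ has dropped by one, and we repeat.

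\textbf{Step 2:} We reduce to the case in which some $G_l$ is mobile.

Suppose none is. Then the last slope in Construction~\ref{con:chain} is $2$. Hence $\nu(j^*G_1)<0$ and $\nu(j^*G_p)>1$, and $\nu(j^*G_l)<\nu(j^*G_{l+1})$ for some $l$. By Step 1 we may assume that these two factors lie in consecutive blocks $\cC_i$ and $\cC_{i+1}$. As $t_i-1<s_i<s_{i+1}<t_i$, we have $\chi(G_{l+1},G_l)<0=\chi(G_l,G_{l+1})$.

Cross the gap. The extension $G$ of $G_{l+1}$ by $G_l$ acquires HN factors $G'_1,G'_2,\dots$. Their classes lie in the cone spanned by $[G_l]$ and $[G_{l+1}]$, now ordered from $[G_{l+1}]$ towards $[G_l]$. Suppose that none of them is mobile. Then $\chi(G'_u,G'_v)=0$ for $u<v$. The sign of the skew part of $\chi$ on this plane gives $\chi(G'_v,G'_u)>0$. Therefore
\[
\sum_u\chi(G'_u,G'_u)\leq\chi(G,G)<\chi(G_l,G_l)+\chi(G_{l+1},G_{l+1}).
\]
So the positive integer $\sum_l\chi(G_l,G_l)$ decreases until a mobile factor appears.

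\textbf{Step 3:} Assume that some $G_l$ is mobile. We argue by induction on the total multiplicity of the exceptional factors.

Suppose $G_1$ is not mobile. The first mobile factor $M_y$ is then preceded by a factor $E^{\oplus n}$. Apply Step 1 and cross the gap between them. They are replaced by one factor containing $M_y$, which is again mobile, followed by $E^{\oplus n'}$ with $0\leq n'\leq n$. If $n'=n$, the two factors have only changed places. Lemma~\ref{lem:general} and Proposition~\ref{prop:trace}, applied just below $M_y$ before and after crossing, then give $\RHom(M_y,E)=0$. This contradicts \eqref{eq:frame}, because $j^*M_y$ has a stable factor of slope $t_i\notin s_i+\ZZ$. So $n'<n$. If $G_p$ is not mobile, we argue dually.

Finally suppose that $G_1$ and $G_p$ are both mobile. Then $G_1$ has type (c), and type (s) cannot occur after it. As the slopes $t_i$ increase from $0$ to $2$, we have $p=2$, and both factors have type (c). Apply Step 1 and cross the gap. At the wall, $\cO_y$ is a non-split extension of two stable objects. So it is stable after crossing.
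\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gen}]
Put $W_k=\{w<k+1\}$. Let $U_k$ and $U'_k$ be the open sets on which a general $\cO_y$ lies in $\cP(0,k+1)$ and in $\cP(\frac12,k+\frac12)$, respectively. Rotating the phases shows that $U_k\hookrightarrow W_k$ and $U'_k\hookrightarrow W_{k-1}$ are homotopy equivalences. For $k\geq1$ so is $U'_k\hookrightarrow U_k$, by Proposition~\ref{prop:large} and Lemma~\ref{lem:retract}. Hence so is $W_{k-1}\hookrightarrow W_k$.

Adding multiples of $\theta$ to $\re Z$ retracts the pair $(U_0,U_0\cap\Gen(S))$ onto the slice $\re Z(\pt)=0$. On this slice, $\cO_y$ is stable exactly when $\re Z>0$ on its proper non-zero subobjects. This is a convex condition on each fibre. By Proposition~\ref{prop:small} and Lemma~\ref{lem:retract}, $\Gen(S)\hookrightarrow W_0$ is a homotopy equivalence. The open sets $W_k$ exhaust $\Stab(S)$, and Whitehead's theorem concludes the proof.
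\end{proof}

%=========================================================
\section{Contractibility in the absence of $(-2)$-curves}
%=========================================================
\begin{theorem}\label{thm:contr}
If $S$ has no $(-2)$-curves, then $\Stab(S)$ is contractible.
\end{theorem}

We assume throughout this section that $S$ has no $(-2)$-curves. Let $\Sigma\subset\Gen(S)$ be the slice on which $Z(\pt)=-1$ and a general $\cO_y$ has phase $1$. Then $\Gen(S)\cong\Sigma\times\CC$.

\subsection{Unstable points}
By adjunction, every irreducible curve disjoint from $C$ is nef. So a non-zero sheaf $F$ supported away from $C$ has $\ext^1(F,F)=2\hom(F,F)+c_1(F)^2\geq2$. On a surface, the groups $\Ext^1(\cH^i(W),\cH^i(W))$ survive in the spectral sequence converging to $\Ext^*(W,W)$. Therefore
\begin{equation}\label{eq:ext1}
\ext^1(W,W)\geq2\quad\text{if some }\cH^i(W)\neq0\text{ is supported away from }C.
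\end{equation}

\begin{lemma}\label{lem:special}
Let $\sigma\in\Sigma$ and $y\in C$.
\begin{enumerate}
\item An exceptional object $E$ with $j^*E\cong\cO_y$ is a line bundle $\cO_\Gamma(n)$ on a $(-1)$-curve $\Gamma\ni y$.
\item If $\phi^+(\cO_y)>1>\phi^-(\cO_y)$, or if $\cO_y$ is strictly semistable, then the stable factors of $\cO_y$ are $E_y=\cO_\Gamma(n)$ and $E'_y=\cO_\Gamma(n-1)[1]$, for a $(-1)$-curve $\Gamma$. Moreover $\phi(E'_y)\geq\phi(E_y)-1$, and the curves of different such points are disjoint.
\item If $\cO_y$ is stable for all $y\in C$, then $\sigma$ is geometric.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Near $C$ the object $E$ is a sheaf, so by \eqref{eq:ext1} it is a sheaf. It is pure, since $\Hom(E,E)=\CC$. Its support cycle is $\Gamma+D$, where $\Gamma$ is irreducible with $\Gamma\cdot C=1$, and $D$ is disjoint from $C$. Now $-1=(\Gamma+D)^2\geq\Gamma^2\geq-1$. So $\Gamma$ is a $(-1)$-curve disjoint from $D$. As $E$ is indecomposable, $D=0$.

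(2) Let $E$ be a stable subobject of the first HN factor, and truncate at the largest iterated extension of $E$ in it. If the trace were non-zero, Lemmas~\ref{lem:def} and~\ref{lem:fam} would contradict the stability of a general point. So the trace is zero. As in Step 2 of Proposition~\ref{prop:peel}, $E$ is exceptional with $j^*E=\cO_y$. Hence $E=\cO_\Gamma(n)$. Dually, a stable quotient of the last HN factor has the form $\cO_{\Gamma'}(n')[1]$.

We have $\Hom^{\leq0}(\cO_\Gamma(n),\cO_{\Gamma'}(n')[1])=0$, also when the two objects come from different points. This vanishing holds only if $\Gamma\cap\Gamma'=\emptyset$, or if $\Gamma=\Gamma'$ and $n'=n-1$. The bound on the phases follows from $\Ext^1(E_y,E'_y)\neq0$.

(3) By Lemma~\ref{lem:fam}, all points of $C$ have phase $1$. Let $x\notin C$ and $k=\lfloor\phi^+(\cO_x)\rfloor$. If $\phi^+(\cO_x)\notin\ZZ$, let $A$ be the part of $\cO_x$ in $\cP(>k)$. Otherwise, let $A$ be the largest iterated extension of a stable subobject inside the first HN factor. Put $B=\Cone(A\to\cO_x)$, so that $j^*B=j^*A[1]$.

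For all $y\in C$ we have $\Hom^{\leq0}(A,\cO_y[k-1])=0$ and $\Hom^{<0}(\cO_y[k-1],B)=0$. So the derived fibres of $B$ along $C$ lie in degree $-k-1$ only. For general $y$ also $\Hom(\cO_y[k-1],B)=0$, so these fibres vanish. Thus $A$ and $B$ are supported where $\omega_S$ is trivial. Mukai's lemma (see \cite[Section~2]{BB17}) gives $\ext^1(A,A)+\ext^1(B,B)\leq2$, and \eqref{eq:ext1} gives $B=0$. Since $Z(\pt)$ is real and $\Hom(\cO_x,\cO_x)=\CC$, the object $\cO_x$ is stable. Lemma~\ref{lem:fam}, applied to an ample curve through $x$, shows that its phase is $1$.
\end{proof}

\subsection{Contraction onto the geometric locus}
Let $V_k\subset\Sigma$ be the open set on which $\cO_y\in\cP(1-\frac k2,1+\frac k2)$ for \emph{all} $y\in C$.

\begin{lemma}\label{lem:V1}
The inclusion $V_1\hookrightarrow\Sigma$ is a homotopy equivalence.
\end{lemma}
\begin{proof}
Let $k\geq1$, $\sigma\in V_{k+1}$ and $c=\frac{k+1}2$. The sets $V_k$ and $V_{k+1}$ meet $\FF_c(\sigma)$ in convex sets. By Lemma~\ref{lem:retract} it suffices to show that $\FF_c(\sigma)$ meets $V_k$.

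Run Construction~\ref{con:chain} as long as the phases exceed $c$. Only type (t) occurs. By Lemma~\ref{lem:special}(1) and semiorthogonality, the resulting $\cA$ is generated by line bundles on disjoint $(-1)$-curves. All $B_y$ lie in $\cP(\leq c)$, and $a,b$ are t-exact for $\cP(>c)$.

Let $k\geq2$. Shear $\cA$ until $\phi^+(\cO_y)<1+\frac k2$ for all $y$. The points with $A_y=0$ are unaffected. The others keep $\phi^+(\cO_y)>c\geq\frac32$, so they have $\phi^-(\cO_y)>\frac12$ by Lemma~\ref{lem:special}(2). The dual operation takes place in the same fibre, and it brings us into $V_k$.

Let $k=1$. Every $\cO_y$ which is not semistable is as in Lemma~\ref{lem:special}(2), and the corresponding $E_y$ generate $\cA$. On the heart, $|\chi(E_y,-)|$ is bounded by a multiple of $\theta$. By Lemma~\ref{lem:valid} we may add multiples of these forms to $Z$, so that all $\re Z(E_y)=-\frac12$. The result lies in $V_1$.
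\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:contr}]
Put $G=\Sigma\cap\Geo(S)$. It is contractible by \cite{Rek23}. By Theorem~\ref{thm:gen} and Lemma~\ref{lem:V1}, it suffices to show that $G\hookrightarrow V_1$ is a weak homotopy equivalence.

\textbf{Step 1:} We show that each $\sigma\in V_1$ is glued from a geometric stability condition on a blow-down.

Let $y_1,\dots,y_r$ be the points of $C$ which are not stable. Let $E_i=\cO_{\Gamma_i}(n_i)$ and $E'_i$ be their stable factors, and let $\pi\colon S\to S'$ contract the $\Gamma_i$. Put $\cA=\langle E_1,\dots,E_r\rangle$. Up to a twist, $\cB=\pi^*\D^b(S')$, and the $B_y$ are the skyscraper sheaves of the anticanonical curve $\pi(C)$. They lie in $\cP(\leq1)$, by the proof of Lemma~\ref{lem:V1}, and in $\cP(>\frac12)$. So they are semistable of phase $1$.

Lemma~\ref{lem:glue} applies to the aisle $\cU$ generated by $\cP(>1)$ and the $E_i$. Hence $\sigma$ restricts to a stability condition $\sigma'$ on $S'$. The surface $S'$ has no $(-2)$-curves. No $(-1)$-curve passes through $\pi(y_i)$, since its strict transform would be a $(-2)$-curve. By Lemma~\ref{lem:special}, $\sigma'$ is geometric. By (G1), the aisle $\cU$, and hence $\sigma$, is determined by $Z$ and the $E_i$.

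\textbf{Step 2:} We show that $Z\mapsto Z+\alpha\rk$, for $\alpha\geq0$, defines a flow on the pair $(V_1,G)$.

Let $W$ be stable of phase in $(1-\eps,1]$, and different from the $E_i$. Then $bW$ is a quotient of $W$ in the heart $\cU[-1]\cap\cU^\perp$. So it lies in $\cP'(1-\eps,1]$, and it has the same rank as $W$. By (G1) and Lemma~\ref{lem:valid}(2) for $\sigma'$, we get $\limsup\rk W/\|W\|\leq0$ as $\eps\to0$. The dual argument treats the phases in $[1,1+\eps)$. So the ray lies in $\FF(\sigma)$ by Lemma~\ref{lem:valid}(2). Along it, the stable points stay stable. The factors of the other points have rank zero, so their phases do not move.

\textbf{Step 3:} Let $V^+\subset V_1$ be the open set of those $\sigma$ for which $\FF_{1/2}(\sigma)$ meets $G$. We show that the flow carries each compact subset of $V_1$ into $V^+$.

Let $Z_\eps$ agree with $Z$ on $\cB$, and put $Z_\eps(E_i)=\re Z(E_i)+i\eps$. The divisor in $\im Z_\eps$ is $H_\eps=\pi^*H'-\eps\sum\Gamma_i$ with $H'$ ample. It is ample for small $\eps>0$. The charge $Z_0$ depends continuously on $\sigma$, and $H_0^2>0$. By the Hodge index theorem, the following holds after flowing for a long time, which can be chosen uniformly on compact sets. For small $\eps$, one has $\re Z>0$ on every class of positive rank with $|\im Z_\eps|\leq\eps\rk$ which satisfies the Bogomolov inequality. By (G2), $Z_\eps$ is the charge of a geometric stability condition $\tau$.

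We claim that $\phi^+_\tau(E_i'[-1])<\frac12<\phi^-_\tau(E_i)$. A subobject of $E_i'[-1]=\cO_{\Gamma_i}(n_i-1)$ in the heart of $\tau$ is a sheaf. Its torsion part is a subsheaf of $\cO_{\Gamma_i}(n_i-1)$, and its other slope-semistable factors have $0<\im Z_\eps\leq\eps$. All of these have $\re Z>0$. This gives the first inequality, and the second is dual.

Now $E_i\otimes\omega_S=E'_i[-1]$. By Serre duality, $\Ext^{\geq2}(E_i,X)=0$ whenever $X$ lies in $\cH=\cP_\tau(\frac12,\frac32]$ or is $\tau$-stable of phase near $\frac12$. Hence $\chi(E_i,X)\leq0$ in two cases: if $X$ is $\tau$-stable of phase near $\frac12$, and if $X$ is a subobject in $\cH$ of $\cO_y$ with $y\in C\setminus\{y_1,\dots,y_r\}$.

By the first case and Lemma~\ref{lem:valid}, the charge $Z_\eps-i\sum u_i\chi(E_i,-)$ lies in $\FF_{1/2}(\tau)$ for all $u_i\geq0$. For $u_i=\eps-\im Z(E_i)$ we obtain a stability condition $\sigma_1$ with charge $Z$. By the second case, the points $y\neq y_i$ stay stable, so $\sigma_1\in V_1$. The points $y_i$ are not $\sigma_1$-stable, because of their subobjects $E_i$. The $\Gamma_i$ are the only curves $\Gamma$ with $\im Z(\cO_\Gamma)\leq0$, and $n_i$ is fixed by $-1<\re Z(E_i)<0$. So $\sigma_1$ and $\sigma$ have the same objects $E_i$. By Step 1, $\sigma_1=\sigma$. Thus $\sigma\in V^+$.

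\textbf{Step 4:} By Lemma~\ref{lem:retract} with $c=\frac12$, the inclusion $G\hookrightarrow V^+$ is a homotopy equivalence. By Steps 2 and 3, any map from a disc to $V_1$ which sends the boundary to $G$ can be moved into $V^+$, keeping the boundary in $G$. Hence $G\hookrightarrow V_1$ is a weak homotopy equivalence.
\end{proof}

%=========================================================
\end{document}
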